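# Extensions between Weyl modules are bounded and automatic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group in characteristic $p>0$. We prove that $\dim\operatorname{Ext}^i_G(\Delta(\lambda),\Delta(\mu))$ is bounded in terms of $i$ and the root system alone. This answers a question of Erdmann, Hannabuss and Parker. For fixed $G,p,i$, this dimension is computed by a finite automaton from the base-$p$ digits of $\lambda$ and $\mu$, and it stabilizes along every sequence $(\lambda+p^a\gamma,\mu+p^a\delta)$. We prove the corresponding results for the cohomology of Specht modules in all degrees and all characteristics. In particular, we solve Hemmer's generic cohomology problem for Specht modules.

## 1. Introduction

Let $G$ be a connected reductive group over an algebraically closed field of characteristic $p>0$, with maximal torus $T$, root system $\Phi$ and Weyl modules $\Delta(\lambda)$. Put
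$$e_i(\lambda,\mu)=\dim\operatorname{Ext}^i_G(\Delta(\lambda),\Delta(\mu)).$$
For a partition $\lambda$ of $d$, let $S^\lambda$ be the Specht module of the symmetric group $\Sigma_d$.

### 1.1. Previous results

*Periodicity.* For $GL_n$, Maliakas and Stergiopoulou [MS1] proved, under explicit hypotheses, that $e_i$ is unchanged when a large power of $p$ is added to the first parts of $\lambda$ and $\mu$. Harman [Ha] and Nagpal and Snowden [NS] proved first-row periodicity theorems for symmetric groups. Sufficient conditions for invariance of $e_0$ under more general shifts are given in [EMS].

*Recursions.* For $SL_2$, Parker [Pa] determined all $e_i$ recursively. For $GL_3$, the function $e_0$ was determined by Cox and Parker [CP] for $p>2$, and recently by Maliakas and Stergiopoulou [MS2] for $p=2$. It is at most $1$.

*Bounds.* Erdmann, Hannabuss and Parker [EHP] asked whether $e_i$ is bounded for fixed $G$ and $i$. Baier, Lamzin and Miemietz [BLM] proved this for $GL_2$. To my knowledge the question was open even for $i=0$ and $G=GL_4$. A bound must depend on the rank [Do] and on $i$ [EHP]. The analogue for simple modules holds for $i=1$ [PS], but fails for $SL_2$ and $i=2$ [St].

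*Generic cohomology.* Hemmer [H2, Problem 5.7] asked whether there is a constant $c(i)$ such that
$$H^i(\Sigma_{p^ad},S^{p^a\lambda})\cong H^i(\Sigma_{p^{a+1}d},S^{p^{a+1}\lambda})$$
for all $d$, all $\lambda\vdash d$ and all $a\ge c(i)$. This was known for $i=0$, and for $i=1$ with $p$ odd [H1, DG]. The analogue for Young modules is proved in [CHN].

### 1.2. New results

Give $\mathbb Z^r$ the maximum norm $|\cdot|$, and let $f:\mathbb Z^r\to\mathbb N$.

Call $f$ **$p$-automatic** (compare [AS]) if there are only finitely many functions of the form
$$\psi\mapsto f(\chi+p^s\psi),\qquad s\ge0,\quad \chi\in\{0,\dots,p^s-1\}^r.$$
Equivalently, $f$ belongs to a finite list $f_1,\dots,f_t$ satisfying a recursion
$$f_u(\epsilon+p\psi)=f_{\sigma(u,\epsilon)}(\psi),\qquad \epsilon\in\{0,\dots,p-1\}^r.$$
The finite table $\sigma$ and the values of the $f_u$ on $\{0,-1\}^r$ then determine $f$.

Call $f$ **$p$-stable** if there is a constant $c$ with the following property. For all $s\ge0$, all $\chi$ with $|\chi|\le p^s$, and all $\psi$, the value $f(\chi+p^a\psi)$ is independent of $a\ge s+c$.

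**Theorem A.** There is a constant $C(\Phi,i)$ such that $e_i(\lambda,\mu)\le C(\Phi,i)$ for all primes $p$ and all dominant weights $\lambda,\mu$.

**Theorem B.** For every $G,p,i$, the function $e_i$ is the restriction to dominant pairs of a $p$-automatic and $p$-stable function on $X(T)^2$.

In particular, $e_i(\lambda+p^a\gamma,\mu+p^a\delta)$ is eventually constant in $a$ whenever these weights are dominant. The threshold does not depend on $\gamma$ or $\delta$.

**Theorem C.** Let $p$ be any prime and let $i\ge0$.

1. On partitions $\lambda$ with at most $n$ parts, of any size $d$, the function $\dim H^i(\Sigma_d,S^\lambda)$ is the restriction of a $p$-automatic and $p$-stable function on $\mathbb Z^n$. It is bounded in terms of $n$ and $i$ alone.
2. There is a constant $c(i)$, depending only on $i$, such that for every $d$ and every $\lambda\vdash d$, the dimension of $H^i(\Sigma_{p^ad},S^{p^a\lambda})$ is independent of $a\ge c(i)$.
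3. This stable value is zero if $\lambda$ has more than $4i+1$ parts. If $\lambda$ has at most $4i+1$ parts and $i\le2p-4$, then
$$H^i(\Sigma_{p^ad},S^{p^a\lambda})\cong H^i\big(B,p^a(\lambda-d\varepsilon_1)\big)\qquad(a\ge c(i)),$$
where $B\subset GL_{4i+1}$ is the group of lower triangular matrices.

Part 2 solves Hemmer's problem, with a constant that is also independent of $p$. Part 1 gives stabilization for the arbitrary shifts $\lambda+p^a\gamma$ of [H1, Problem 8.3.1].

For $0\le i\le p-3$ and partitions of $d$ with at most $n$ parts, $\dim\operatorname{Ext}^i_{\Sigma_d}(S^\mu,S^\lambda)$ equals $e_i(\lambda,\mu)$ for $GL_n$, by [CL] and [KN, Theorem 6.4]. So Theorems A and B apply to these groups as well. For odd $p$, this covers the arbitrary shifts of Hom spaces in [H2, Problem 5.4].

Our constants are not explicit. Stability here compares large shifts with one another. It does not assert the equality with the unshifted value that [MS1] obtains under its hypotheses.

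### 1.3. Method

The numbers $e_i$ are dimensions of line bundle cohomology on the stack $B\backslash G/B$. Pushing forward by Frobenius removes one base-$p$ digit from the weight. The main result, Theorem 4.1, says that in each cohomological degree all iterated pushforwards have bounded size. Over $\mathbb F_p$ there are then only finitely many truncated pushforwards, and these are the states of the automaton.

The use of local cohomology along Bruhat cells goes back to Kempf [Ke]. Our weight estimates are in the spirit of [CPSK].

## 2. Two stacks with finitely many points

Extending scalars does not change the dimensions in question, so we work with split groups over $k=\mathbb F_p$. As in [Jan], the Borel subgroup $B$ corresponds to the negative roots, and $\nabla(\lambda)=\operatorname{ind}_B^G\lambda$.

We consider two actions of a solvable group $J$ on a smooth affine variety $Y=\operatorname{Spec}A$.

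- **Case I.** $J=B\times B$ acts on $Y=G$ by left and right translation.
- **Case II.** $J=B\subset GL_n$ acts on $Y=W$, the dual of the natural module.

In both cases there are finitely many orbits $O_w\cong J/J_w$. Here $J_w=T_w\ltimes U_w$ is the stabilizer of a rational point, $T_w$ is a split torus, and $U_w$ is smooth, connected and unipotent. Let $N_w$ be the normal space to $O_w$ at that point. Put $Y_w=\overline{O_w}$, and write $u\le w$ if $O_u\subset Y_w$. We use two further properties.

**(P)** Some cocharacter of $T_w$ is positive on all weights of $\operatorname{Lie}U_w\oplus N_w^*$.

**(F)** Each $Y_w$ is strongly $F$-regular. That is, for $0\ne f\in k[Y_w]$ there is $q=p^e>1$ such that $a\mapsto fa^q$ is a split injection of $k[Y_w]$-modules, the target being a module through the $q$th power map.

In Case I the orbits are the cells $BwB$, and $J_w\cong B\cap wBw^{-1}$. Both $\operatorname{Lie}U_w$ and $N_w^*=(\mathfrak g/(\mathfrak b+w\mathfrak b))^*$ have weights $\Phi^-\cap w\Phi^-$. So $-2\rho^\vee$ satisfies (P). Schubert varieties are strongly $F$-regular [LRT], and $Y_w$ is locally the product of one with $B$. This gives (F).

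In Case II let $W_t$ be the span of the weight spaces of weights $-\varepsilon_1,\dots,-\varepsilon_t$. The orbits are $O_0=\{0\}$ and $O_t=W_t\setminus W_{t-1}$, so (F) is clear. The weights of $N_t^*$ are the $\varepsilon_j$ with $j>t$. The cocharacter $\varepsilon_j\mapsto j-t$ of $T_t$ satisfies (P).

Fix an identification $\Lambda=X(J)\cong\mathbb Z^r$. Restriction $\Lambda\to X(T_w)$ is surjective. Since (P) is an open condition, we can choose an injective homomorphism
$$h_w:X(T_w)\to\mathbb Z^{r_w}$$
whose coordinates all satisfy (P) and include the cocharacter just given. We also apply $h_w$ to elements of $\Lambda$. An inequality such as $h_w(\chi)\ge C$ refers to every coordinate. The poset of orbits, the lattices and the maps $h_w$ do not depend on $p$.

**All constants in Sections 2 and 3 are independent of $p$.**

### Sheaves

Let $\mathcal X=[Y/J]$. A quasi-coherent sheaf on $\mathcal X$ is a $J$-equivariant $A$-module, and its cohomology is its rational $J$-cohomology. Let $\mathbf D^+$ and $\mathbf D^b$ be the derived categories of bounded-below and bounded complexes with coherent cohomology. Write $K(\chi)=K\otimes\chi$. Let $I_w$ be the ideal of $Y_w$, and put $\mathcal O_w=\mathcal O/I_w$.

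The orbit $O_w$ is closed in the open substack $\mathcal U_w$ formed by the orbits $O_v$ with $v\ge w$. Let $H^m_w(K)$ be the cohomology of $K$ on $\mathcal U_w$ with supports in $O_w$. For a closed union of orbits $Z$, including $Z=Y$, excision gives
$$\dim H^m_Z(\mathcal X,K)\le\sum_{O_w\subset Z}\dim H^m_w(K).\tag{2.1}$$

Let $F:\mathcal X\to\mathcal X$ be the Frobenius morphism. It is flat. If $J_{(s)}$ denotes the $s$th Frobenius kernel, then
$$R^mF^s_*M=H^m(J_{(s)},M)^{(-s)},$$
with $a\in A$ acting through $a^{p^s}$. Thus $RF^s_*$ preserves $\mathbf D^+$. The projection formula gives
$$H^m_w\big((RF^s_*K)(\psi)\big)=H^m_w\big(K(p^s\psi)\big),\tag{2.2}$$
and likewise for $H^m(\mathcal X,-)$. In degrees at most $j$, all these functors depend only on the truncation $\tau_{\le j}K$.

In Case I, Frobenius reciprocity and the tensor identity give
$$H^m(\mathcal X,\mathcal O(\lambda,\mu))=H^m(G,R\operatorname{ind}_B^G\lambda\otimes R\operatorname{ind}_B^G\mu).\tag{2.3}$$
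Let $\ell=\dim G/B$. For dominant $\lambda,\mu$, Kempf vanishing and Serre duality yield
$$e_i(\lambda,\mu)=\dim H^{i+\ell}\big(\mathcal X,\mathcal O(-w_0\lambda,\ w_0\mu-2\rho)\big).\tag{2.4}$$

**Lemma 2.1.** Every $K\in\mathbf D^b$ is represented by a bounded-above complex with terms $\mathcal O\otimes V^m$, where the $V^m$ are finite-dimensional $J$-modules. It is also represented by a bounded-below complex of this form. For $K=\mathcal O_w$, the dimension and weights of each $V^m$ can be bounded independently of $p$.

*Proof.* Every coherent sheaf is a quotient of some $\mathcal O\otimes V$, which gives the first complex. Since $Y$ is smooth, $K$ is perfect. Resolving its dual and dualizing gives the second complex.

Both constructions work over $\mathbb Z$ with $\mathbb Z$-free modules $V^m$. Indeed, $A_{\mathbb Z}$ is regular, and every finitely generated $J_{\mathbb Z}$-module is a quotient of one that is $\mathbb Z$-free of finite rank [Se]. Apply them to the flat closure of $Y_{w,\mathbb Q}$ in $Y_{\mathbb Z}$. Its fibre is $Y_w$ for all but finitely many $p$, so reduction gives the required complexes for those primes. The remaining primes only enlarge the constants. ∎

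Note that $\mathcal O\otimes V$ is filtered by the $\mathcal O(\eta)$, where $\eta$ runs over the weights of $V$.

**Lemma 2.2.** There is a nonzero $J$-eigenvector $f_w\in k[Y_w]$ whose weight $\delta_w$ satisfies $\delta_w|_{T_w}=0$ and $h_u(\delta_w)>0$ for all $u<w$.

*Proof.* Take a nonzero eigenvector in the ideal of $Y_w\setminus O_w$. It vanishes nowhere on $O_w$, so its weight is trivial on $T_w$. Let $u<w$. By Krull's intersection theorem on $\mathcal U_u$, it has a nonzero leading term in $I_u^t\mathcal O_w/I_u^{t+1}\mathcal O_w$ for some $t\ge1$. Hence $\delta_w|_{T_u}$ is a weight of $\operatorname{Sym}^tN_u^*$. ∎

The two conditions on $\delta_w$ do not involve $p$. When only the character is needed, we fix one choice for all $p$.

## 3. Local estimates

Sheaves on $[O_w/J]$ are $J_w$-modules. For $\nu\in X(T_w)$, let $k_\nu$ be the corresponding simple sheaf, regarded as a sheaf on $\mathcal U_w$. Thus $\mathcal O_w(\psi)|_{\mathcal U_w}=k_\nu$ whenever $\psi$ lifts $\nu$.

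The Hochschild complex shows that
$$H^a(\mathcal U_w,k_\nu)=H^a(J_w,\nu)\ \text{ is a subquotient of }\ (\nu\otimes k[U_w]^{\otimes a})^{T_w}.\tag{3.1}$$
By (P), this vanishes unless $h_w(\nu)\ge0$. The normalized complex also gives $H^*(J_w,k)=k$.

**Lemma 3.1.** We have $H^m_w(\mathcal O(\chi))=0$ unless $h_w(\chi)\ge0$. Its dimension is bounded in terms of $m$ and $|h_w(\chi)|$.

*Proof.* The local cohomology sheaves of $\mathcal O$ along the smooth subvariety $O_w$ vanish except in degree $\operatorname{codim}O_w$. In that degree there is an exhaustive increasing filtration with quotients
$$\det N_w\otimes(\operatorname{Sym}^tN_w^*)^*,\qquad t\ge0.\tag{3.2}$$
Now apply (3.1). By (P), the module $\det N_w\otimes\operatorname{Sym}N_w\otimes k[U_w]^{\otimes a}$ has finite-dimensional weight spaces, and all its weights have $h_w\le0$. Its character does not depend on $p$. ∎

By Lemma 2.1 and (2.1), it follows that $H^m_w(K)$ and $H^m(\mathcal X,K)$ are finite-dimensional for all $K\in\mathbf D^+$. Since objects of $\mathbf D^b$ are perfect, *all Hom sets in $\mathbf D^b$ are finite*.

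**Definition.** A sheaf has **size at most $C$** if it has a filtration with at most $C$ quotients, each of the form $\mathcal O_v(\eta)$ with $|\eta|\le C$. A complex has size at most $C$ if its cohomology lies in degrees $0,\dots,C$ and each cohomology sheaf has size at most $C$.

**Lemma 3.2.** Given $C$ and $m$, there is $C'$ such that for every $P$ of size at most $C$ and every $\psi$,
$$\dim H^m_w(P(\psi))\le C'\max\{\dim H^a_w(\mathcal O(\psi+\eta)):0\le a\le C',\ |\eta|\le C'\}.$$
The same holds with $H^*(\mathcal X,-)$ in place of $H^*_w$. In particular, $H^m_w(P(\psi))$ vanishes unless $h_w(\psi)\ge-C''$, for some $C''=C''(C,m)$. Its dimension is bounded when $|h_w(\psi)|$ is bounded.

*Proof.* By long exact sequences, reduce to $P=\mathcal O_v$. Use the bounded-below complex of Lemma 2.1. Only its terms in degrees at most $m$ contribute. The last assertions follow from Lemma 3.1. ∎

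The **weights at $w$** of a sheaf $M$ are the $\nu$ for which $k_\nu$ is a subquotient of $M|_{\mathcal U_w}$. Call a coherent sheaf $M$ **finite at $w$** if $M|_{\mathcal U_w}$ is supported on $O_w$. This restriction then has finite length, and we speak of its length and socle at $w$.

For such $M$ we have $H^0_w(M(-\psi))=\operatorname{Hom}_{\mathcal U_w}(\mathcal O(\psi),M)$. So if $\psi$ lifts $\nu$, then
$$\operatorname{Hom}_{\mathcal U_w}(k_\nu,M)\subset H^0_w(M(-\psi)).\tag{3.3}$$
The right side vanishes unless $\nu$ is a weight of $M$ at $w$, because a nonzero finite-length quotient of $\mathcal O(\psi)|_{\mathcal U_w}$ supported on $O_w$ maps onto $k_\nu$.

**Lemma 3.3.** Let $M$ be finite at $w$. Its formal character at $w$ satisfies, coefficientwise,
$$\operatorname{ch}M\le\operatorname{ch}(\operatorname{soc}M)\cdot\operatorname{ch}k[U_w]\cdot\operatorname{ch}\operatorname{Sym}N_w.\tag{3.4}$$
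Suppose that all its weights at $w$ have $h_w\ge-C$, and that $H^0_w(M(\psi))=0$ unless $h_w(\psi)\ge-C$. Then all its weights at $w$ have $|h_w|\le C$. Moreover, its length at $w$ is at most $C'$ times the length of its socle, where $C'$ depends only on $C$.

*Proof.* Work on $\mathcal U_w$, and let $M_t\subset M$ be the subsheaf killed by $I_w^t$. Multiplication embeds $M_{t+1}/M_t$ in $\mathcal Hom(I_w^t/I_w^{t+1},M_1)$. The $J_w$-module $M_1$ embeds in the injective hull of its socle, which is $\operatorname{soc}M\otimes k[U_w]$. This proves (3.4).

By (3.3), the socle weights have $h_w\le C$. By (3.4), so do all weights. Finally, only weights of $k[U_w]\otimes\operatorname{Sym}N_w$ with $h_w\ge-2C$ can contribute to $\operatorname{ch}M$. These span a finite-dimensional space. ∎

**Lemma 3.4.** For each $m$ there is $C$ such that, whenever $s\ge0$ and $|\chi|\le p^s$, all weights at $w$ of $R^mF^s_*\mathcal O_v(\chi)$ have $h_w\ge-C$.

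*Proof.* Put $q=p^s$, $L=\mathcal O_v(\chi)$, $M=R^mF^s_*L$ and $I=I_w$. Let $\nu$ be a weight of $M$ at $w$. By Artin–Rees, it is a weight of $M/I^tM$ for some $t$.

The Hochschild complex $L\otimes k[J_{(s)}]^{\otimes\bullet}$ is a complex of finitely generated $A$-modules, with $a$ acting through $a^q$. Its reduction modulo $I^{t'}$ is the Hochschild complex of $\bar L=L/(I^{t'})^{[q]}L$, where $[q]$ denotes the Frobenius power of an ideal. Apply Artin–Rees to the submodule of cocycles. For large $t'$, it shows that the kernel of $M\to R^mF^s_*\bar L$ lies in $I^tM$.

Hence $\nu$ is a weight of $R^mF^s_*\bar L$. Since $\bar L$ is finite at $w$, it is a weight of
$$R^mF^s_*k_\eta=H^m((J_w)_{(s)},\eta)^{(-s)}$$
for some weight $\eta$ of $\bar L$. The $I$-adic filtration gives $h_w(\eta)\ge h_w(\chi)$. Also, $q\nu-\eta$ is a weight of $k[(U_w)_{(s)}]^{\otimes m}$. Therefore
$$h_w(\nu)\ge q^{-1}h_w(\chi)-m\,h_w(\det\operatorname{Lie}U_w),$$
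and the right side is bounded below. ∎

## 4. The boundedness theorem

**Theorem 4.1.** Fix $m$ and $p$. The sheaves
$$R^mF^s_*\mathcal O(\chi),\qquad s\ge0,\quad|\chi|\le p^s,$$
have bounded size. In Case I, with $G$ semisimple and simply connected, the bound can be chosen independently of $p$.

The next lemma is needed only for independence of $p$. It uses two known results.

- The length of the baby Verma module $\widehat Z'_1(\lambda)=\operatorname{ind}_B^{G_1B}\lambda$ is bounded in terms of $\Phi$. For large $p$, this follows from the independence of $p$ of its regular-block composition multiplicities [AJS] and the translation principle. For the remaining primes, use its dimension $p^\ell$.
- For fixed $\Phi,m,e$, the dimension of $\operatorname{Ext}^m_G(L(\lambda),L(\mu))$ is bounded over all $p$ and all $p^e$-restricted weights $\lambda,\mu$ [PS, §7].

**Lemma 4.2.** In Case I, let $G$ be semisimple and simply connected. For fixed $m$ and $\kappa$, the dimension of $H^m(\mathcal X,\mathcal O(\chi))$ is bounded over all $p$ and all $|\chi|\le\kappa p$.

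*Proof.* Let $|\lambda|\le\kappa p$. The $G_1B$-module $\widehat Z'_1(\lambda)$ has boundedly many composition factors $L(\nu_0)\otimes p\nu_1$, with $\nu_0$ restricted and $\nu_1$ bounded. By [Jan, II.9],
$$R^a\operatorname{ind}_B^G\lambda=R^a\operatorname{ind}_{G_1B}^G\widehat Z'_1(\lambda),\qquad R^a\operatorname{ind}_{G_1B}^G(L(\nu_0)\otimes p\nu_1)=L(\nu_0)\otimes(R^a\operatorname{ind}_B^G\nu_1)^{(1)}.$$
By base change from $\mathbb Z$, the dimensions and weights of the modules $R^a\operatorname{ind}_B^G\nu_1$ are bounded. Steinberg's tensor product theorem now shows that $R^a\operatorname{ind}_B^G\lambda$ has bounded length. Its composition factors are $p^e$-restricted for a fixed $e$. Apply (2.3) and the second result above. ∎

*Proof of Theorem 4.1.* We prove boundedness on three families of triples $(p,s,\chi)$ with $|\chi|\le p^s$, in this order:

- (a) $p$ is fixed and $s$ is arbitrary;
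- (b) $G$ is as in Lemma 4.2, $p$ is arbitrary and $s=1$;
- (c) $G$ is as in Lemma 4.2, and both $p$ and $s$ are arbitrary.

"Bounded" means bounded on the family under consideration. Only Step 4 distinguishes the families.

Put $K=RF^s_*\mathcal O(\chi)$. By induction on $m$, assume that $\tau_{<m}K$ has bounded size. Let $Z$ be a closed union of orbits. Suppose that for every member of the family we have found $Q\subset\mathcal H^m(K)$, of bounded size, such that
$$M=\mathcal H^m(K)/Q$$
is supported on $Z$. Initially $Z=Y$ and $Q=0$. Choose an orbit $O_w$ open in $Z$, so that $M$ is finite at $w$. We will enlarge $Q$, keeping its size bounded, until $M$ is supported on $Z\setminus O_w$. Since there are finitely many orbits, this proves the theorem.

Let $P\subset K$ be the subcomplex that agrees with $K$ below degree $m$, consists in degree $m$ of the cocycles with class in $Q$, and is zero above degree $m$. It has bounded size. Put $K'=K/P$. Its lowest cohomology sheaf is $M$, in degree $m$. So for every $u$ and $\psi$,
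$$H^0_u(M(\psi))=H^m_u(K'(\psi)),\qquad H^1_u(M(\psi))\subset H^{m+1}_u(K'(\psi)).\tag{4.1}$$

**Step 1. There is $C$ such that, for all $u$, both $H^0_u(M(\psi))$ and $H^1_u(M(\psi))$ vanish unless $h_u(\psi)\ge-C$.**

By (2.2) and Lemma 3.1, $H^*_u(K(\psi))$ vanishes unless $h_u(\psi)\ge-p^{-s}h_u(\chi)$. The right side is bounded. Lemma 3.2 gives a bound of the same kind for $H^a_u(P(\psi))$ with $a\le m+2$. Now use the triangle $P\to K\to K'$ and (4.1).

**Step 2. There is $C_1$ such that all weights $\nu$ of $M$ at $w$ satisfy $|h_w(\nu)|\le C_1$.**

This follows from Step 1 and Lemmas 3.4 and 3.3. Here Lemma 3.4 is applied to the open orbit $v$, for which $\mathcal O_v=\mathcal O$. Since $h_w$ is injective, these weights lie in a fixed finite set. Choose a lift $\tilde\nu\in\Lambda$ of each.

**Step 3. For each such $\nu$ there is a fixed lift $\psi_\nu$ for which the restriction map**
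$$\operatorname{Hom}_{\mathcal X}(\mathcal O_w(\psi_\nu),M)\to\operatorname{Hom}_{\mathcal U_w}(k_\nu,M)$$
**is surjective.**

Take $\psi=\tilde\nu+t\delta_w$ and $E=R\mathcal Hom(\mathcal O_w(\psi),M)$. The cokernel of restriction embeds in the first cohomology of $E$ with supports in $\mathcal X\setminus\mathcal U_w$. Since $E$ is supported on $Y_w$, it suffices by (2.1) to show that $H^1_u(E)=0$ for all $u<w$.

Resolve $\mathcal O_w$ on the left as in Lemma 2.1. Then it suffices that $H^0_u$ and $H^1_u$ vanish on $M(\eta-\psi)$, for $\eta$ in a fixed finite set. As $h_u(\delta_w)>0$, Step 1 gives this for a fixed large $t$.

**Step 4. The socle of $M$ at $w$ has bounded length.**

For family (b), Step 3 gives
$$\begin{aligned}\dim\operatorname{Hom}_{\mathcal U_w}(k_\nu,M)&\le\dim H^0(\mathcal X,M(-\psi_\nu))\\&\le\dim H^m(\mathcal X,\mathcal O(\chi-p\psi_\nu))+\dim H^{m+1}(\mathcal X,P(-\psi_\nu)).\end{aligned}$$
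Both terms are bounded, by Lemmas 4.2 and 3.2.

For families (a) and (c), first observe:

$(*)$ *For fixed $a$ and $\kappa$, the dimension of $H^a_w(\mathcal O(\theta))$ is bounded for $|h_w(\theta)|\le\kappa p$.*

In (a), this is Lemma 3.1. In (c), write $\theta=\theta_0+p\theta_1$ with $|\theta_0|\le p$. Then $h_w(\theta_1)$ is bounded, and
$$H^a_w(\mathcal O(\theta))=H^a_w\big((\tau_{\le a}RF_*\mathcal O(\theta_0))(\theta_1)\big).$$
So $(*)$ follows from Lemma 3.2 and the result for family (b), already proved in all degrees.

We claim that $\dim H^m_w(\mathcal O(\theta))$ is bounded over **all** $\theta\in\Lambda$. Let $\|h_w\|$ be the operator norm of $h_w$ on $\Lambda$, and put $\kappa=C_1+\|h_w\|+1$. If $|h_w(\theta)|\le\kappa$, use Lemma 3.1. Otherwise choose $s\ge0$ such that
$$\kappa<p^{-s}|h_w(\theta)|\le\kappa p.$$
Write $\theta=\chi+p^s\psi$ with $|\chi|\le p^s$. Then
$$C_1<|h_w(\psi)|\le2\kappa p.$$

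Consider the objects $K,P,K',M$ attached to this member $(p,s,\chi)$ of the family. By Step 2, $-\psi$ does not restrict to a weight of $M$ at $w$. Hence $H^m_w(K'(\psi))=H^0_w(M(\psi))=0$. Consequently
$$H^m_w(P(\psi))\longrightarrow H^m_w(K(\psi))=H^m_w(\mathcal O(\theta))$$
is surjective. Its source has bounded dimension by Lemma 3.2 and $(*)$. This proves the claim.

For an arbitrary member of the family, (3.3) and (4.1) now give
$$\dim\operatorname{Hom}_{\mathcal U_w}(k_\nu,M)\le\dim H^m_w(\mathcal O(\chi-p^s\tilde\nu))+\dim H^{m+1}_w(P(-\tilde\nu)).$$
The right side is bounded by the claim and Lemma 3.2. Summing over the finitely many $\nu$ completes Step 4.

**Step 5. Enlarging $Q$.**

By Step 4 and Lemma 3.3, $M$ has bounded length at $w$. If this length is positive, choose an embedding $k_\nu\to M|_{\mathcal U_w}$. By Step 3 it extends to a map $\mathcal O_w(\psi_\nu)\to M$. This map is injective, since it is injective on $O_w$ and $Y_w$ is integral.

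Replace $Q$ by the preimage in $\mathcal H^m(K)$ of the image of this map. The size of $Q$ is still bounded, and the length of $M$ at $w$ has dropped by one. The new $M$ is a quotient of the old one, so Step 2 remains valid. Steps 1 and 3 hold with new constants, since they use only that $Q$ has bounded size. After a bounded number of repetitions, $M$ vanishes on $\mathcal U_w$. ∎

**Proof of Theorem A.** The Ext group is either zero or equal to the corresponding group for the simply connected cover of the derived group. So assume $G$ is semisimple and simply connected. Given $\chi$, choose $s$ with $|\chi|\le p^s$. Then
$$H^m(\mathcal X,\mathcal O(\chi))=H^m(\mathcal X,\tau_{\le m}RF^s_*\mathcal O(\chi)).$$
By Theorem 4.1, Lemma 3.2 and (2.1), its dimension is bounded independently of $p$ and $\chi$. Apply (2.4). ∎

**Corollary 4.3.** Fix $p$, $j$ and $K\in\mathbf D^+$. The complexes $\tau_{\le j}RF^s_*(K(\chi))$, for $s\ge0$ and $|\chi|\le p^s$, fall into finitely many isomorphism classes.

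*Proof.* Hom sets in $\mathbf D^b$ are finite. So a finite set of sheaves gives rise to only finitely many kernels, cokernels and extensions. Likewise, there are only finitely many bounded complexes with prescribed cohomology sheaves. It therefore suffices to show, for each $m$, that only finitely many sheaves $R^mF^s_*(K(\chi))$ occur.

For $K=\mathcal O$, this follows from Theorem 4.1. For $K=\mathcal O(\eta)$, write $\eta+\chi=\chi'+p^s\psi$ with $|\chi'|\le p^s$ and $\psi$ bounded, and use the projection formula. The property is preserved by shifts and cones. By Lemma 2.1, $\tau_{\le j}K$ is the truncation of a finite complex with terms $\mathcal O\otimes V$. This proves the general case. ∎

## 5. Stabilization

Corollary 4.3 implies that $\tau_{\le j}RF^a_*K$ is eventually periodic in $a$. We show that it is eventually constant.

**Lemma 5.1.** Suppose $K\in\mathbf D^+$ and $H^m_w(K)=0$ for all $w$ and all $m\le j$.

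1. There is $a_0$ such that $\tau_{\le j}RF^a_*K=0$ for all $a\ge a_0$.
2. Suppose also that $K$ is the cone of a map $\mathcal O_v(\chi)[t]\to RF^s_*\mathcal O_{v'}(\chi')[t']$ with $|\chi|,|\chi'|\le1$. Then $a_0$ can be bounded in terms of $j,t,t'$, independently of $p$.

*Proof.* By (2.2), the vanishing hypothesis is preserved by $RF_*$. Let $M=\mathcal H^m(K)$ be the lowest nonzero cohomology sheaf, and suppose $m\le j$. Choose $O_w$ open in its support. We have $\mathcal H^m(RF^b_*K)=F^b_*M$, and the support of this sheaf is contained in that of $M$. By (3.3),
$$\operatorname{Hom}_{\mathcal U_w}(k_\nu,F^b_*M)\subset H^0_w(M(-p^b\tilde\nu))$$
for any lift $\tilde\nu$ of $\nu$.

For $\nu=0$, take $\tilde\nu=0$. The right side is then $H^m_w(K)=0$. For $\nu\ne0$, the right side vanishes as soon as $p^b$ exceeds $|h_w|$ on all weights of $M$ at $w$. For such $b$, the sheaf $F^b_*M$ has zero socle at $w$, so its support omits $O_w$. Repeating this for finitely many orbits and degrees proves (1).

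In (2), the number of repetitions is bounded. Each $M$ that occurs is the lowest cohomology sheaf of some $RF^a_*K$. The long exact sequence of the cone and Lemma 3.4 bound $h_w$ from below on its weights. By Lemma 3.2 and (2.2), the group $H^0_w(M(\psi))=H^m_w(K(p^a\psi))$ vanishes unless $h_w(\psi)\ge-C$. Both bounds are independent of $p$ and $a$. Lemma 3.3 therefore bounds $|h_w|$ on the weights of $M$, and hence bounds $b$. ∎

**Lemma 5.2.** We have $H^*_w(\mathcal O_w)=k$, in degree $0$, and $H^*_u(\mathcal O_w)=0$ for $u\ne w$.

*Proof.* The first group is $H^*(J_w,k)$. The second vanishes for support reasons unless $u<w$. In that case we adapt the standard argument that a strongly $F$-regular graded ring has negative $a$-invariant.

Let $M$ be a local cohomology sheaf of $\mathcal O_w$ along $O_u$, on $\mathcal U_u$. It is a union of coherent subsheaves that are finite at $u$. Let $h$ be a coordinate of $h_u$. By Lemma 2.1 and (3.2), $h$ is bounded above on the weights of $M$.

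If $M\ne0$, choose a nonzero map $\mathcal O(\psi)\to M$ with $h(\psi)$ maximal. It corresponds to a section $x$ that is a $J$-eigenvector of weight $\psi$. By (F), for some $q>1$ the map $x\mapsto f_wx^q$ is injective on local cohomology. So $f_wx^q$ is a nonzero eigenvector of weight $q\psi+\delta_w$. By maximality,
$$q\,h(\psi)+h(\delta_w)\le h(\psi),$$
and hence $h(\psi)<0$.

Thus $h$ is negative on the socle weights of $M$. By (3.4), it is negative on all weights of $M$. By (3.1), $H^*(\mathcal U_u,M)=0$. The local-to-global spectral sequence finishes the proof. ∎

**Theorem 5.3.** For $K\in\mathbf D^+$ and any $j$, the isomorphism class of $\tau_{\le j}RF^a_*K$ is independent of $a$ for large $a$.

*Proof.* We compare $K$ with a complex $P$ built from the $\mathcal O_w$ and the restriction maps between them. Such a complex has a natural map $P\to RF_*P$.

Let $\mathcal I$ be a bounded-below injective resolution of $K$ by quasi-coherent sheaves on $\mathcal X$. For a closed union of orbits $Z$, put
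$$\Gamma_Z=\varinjlim_t\operatorname{Hom}(\mathcal O/I_Z^t,\mathcal I).$$
This is the complex of sections supported on $Z$, and it computes $H^*_Z(\mathcal X,K)$. Clearly $\Gamma_Z\cap\Gamma_{Z'}=\Gamma_{Z\cap Z'}$. Injectivity, applied to the embeddings
$$\mathcal O/(I_Z^t\cap I_{Z'}^t)\subset\mathcal O/I_Z^t\oplus\mathcal O/I_{Z'}^t,$$
gives $\Gamma_Z+\Gamma_{Z'}=\Gamma_{Z\cup Z'}$. Put $\partial Y_w=Y_w\setminus O_w$. If $O_w$ is open in $Z$, it follows that
$$\Gamma_Z/\Gamma_{Z\setminus O_w}=\Gamma_{Y_w}/\Gamma_{\partial Y_w}.\tag{5.1}$$
The cohomology of this quotient is $E_w:=H^*_w(K)$.

We construct a differential on $E=\bigoplus_wE_w$ and a chain map $\iota:E\to\Gamma_Y$ with the following properties:

- $dE_w\subset\bigoplus_{u<w}E_u$;
- for $e\in E_w$, the element $\iota(e)$ lies in $\Gamma_{Y_w}$ and represents $e$ in (5.1).

Suppose this is done for all $u<w$. By (5.1) and the five lemma, $\bigoplus_{u<w}E_u\to\Gamma_{\partial Y_w}$ is a quasi-isomorphism. Lift a homogeneous basis element $e\in E_w$ to $x\in\Gamma_{Y_w}$. Then $dx$ is a cocycle of $\Gamma_{\partial Y_w}$. So $dx=\iota(e')+dy$ for a cocycle $e'\in\bigoplus_{u<w}E_u$ and some $y\in\Gamma_{\partial Y_w}$. Set $de=e'$ and $\iota(e)=x-y$.

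Now define
$$P=\bigoplus_wE_w\otimes\mathcal O_w,\qquad d(e\otimes f)=\sum_{u<w}(de)_u\otimes f|_{Y_u}\quad(e\in E_w).$$
This is a bounded-below complex of coherent sheaves. By Lemma 5.2, $H^*_w(P)=E_w$. The class $e$ is represented by $e\otimes1$, which on $\mathcal U_w$ is a cocycle supported on $O_w$.

We have $F^{b*}P=\bigoplus_wE_w\otimes\mathcal O/I_w^{[p^b]}$. The quotient map $F^*P\to P$ has an adjoint
$$\beta:P\to RF_*P.$$
Under (2.2), $\beta$ induces the identity on each $H^*_w$, since pullback followed by the quotient map fixes $e\otimes1$.

Put $\tau=\tau_{\le j+2}$. Choose $b$ so that, for every $w$, the ideal $I_w^{[p^b]}$ kills $\iota(E_w)$ in degrees at most $j+3$. The formula $e\otimes f\mapsto f\iota(e)$ then defines a map $F^{b*}\tau P\to\tau K$, with adjoint
$$\alpha:\tau P\to RF^b_*\tau K.$$
Under (2.2), $\alpha$ sends the class of $e\otimes1$ to the class of $\iota(e)$. So it is an isomorphism on $H^m_w$ for all $w$ and all $m\le j+1$.

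Apply Lemma 5.1 to the cones of $\alpha$ and $\beta$. For all large $a$,
$$\tau_{\le j}RF^{a+b}_*K\cong\tau_{\le j}RF^a_*P\cong\tau_{\le j}RF^{a+1}_*P\cong\tau_{\le j}RF^{a+b+1}_*K.\qquad∎$$

**Corollary 5.4.** For $K\in\mathbf D^+$, the functions $\chi\mapsto\dim H^j(\mathcal X,K(\chi))$ and $\chi\mapsto\dim H^j_w(K(\chi))$ are $p$-automatic and $p$-stable.

*Proof.* Put $K_{s,\chi}=\tau_{\le j}RF^s_*(K(\chi))$ for $|\chi|\le p^s$. For either cohomology functor and $a\ge s$,
$$H^j(K(\chi+p^a\psi))=H^j\big((\tau_{\le j}RF^{a-s}_*K_{s,\chi})(\psi)\big).$$
By Corollary 4.3 there are only finitely many $K_{s,\chi}$ up to isomorphism. Taking $a=s$ proves automaticity. Applying Theorem 5.3 to each of them proves stability. ∎

**Proof of Theorem B.** In Case I, identify $X(T)^2$ with $\Lambda$ by $(\lambda,\mu)\mapsto(-w_0\lambda,w_0\mu)$. Apply Corollary 5.4 to $K=\mathcal O(0,-2\rho)$ and $j=i+\ell$, and use (2.4). ∎

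## 6. Specht modules

The usual comparison of $H^i(\Sigma_d,S^\lambda)$ with Ext groups for $GL_n$ holds only for $i\le2p-4$. To reach all degrees, we realize symmetric group cochains as the local cohomology of a coherent complex. From now on we are in Case II.

### 6.1. The cochain complex

Let $\lambda\vdash d$ have at most $n$ parts. Then
$$H^*(B,W^{\otimes d}\otimes\lambda)=\operatorname{Ext}^*_{GL_n}((W^*)^{\otimes d},\nabla(\lambda)).$$
This vanishes in positive degrees, because $(W^*)^{\otimes d}$ has a Weyl filtration. In degree zero, contravariant duality identifies it with the space of highest weight vectors of weight $\lambda$ in $(W^*)^{\otimes d}$. That space is $S^\lambda$, by the kernel intersection theorem [Jam, 17.18].

Let $\mathcal C=\bigoplus_dC^*(\Sigma_d,W^{\otimes d})$, where $C^*$ denotes a cochain complex computing group cohomology. The centre of $GL_n$ separates the different values of $d$. Computing cohomology of $B\times\Sigma_d$ in both orders gives
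$$H^i(\Sigma_d,S^\lambda)=H^i(B,\mathcal C\otimes\lambda).\tag{6.1}$$

Let $D=D(W)=H^0(\mathcal C)$ be the divided power algebra. Following the approach of Nagpal and Snowden [NS], we use its action by transfer. We need this action on cochains.

The group $\Sigma_d$ acts freely on the set of total orders of $\{1,\dots,d\}$. So we may take an $m$-cochain to be an equivariant $W^{\otimes d}$-valued function of $m+1$ total orders. Such a function makes sense on any $d$-element set. For $x\in(W^{\otimes e})^{\Sigma_e}$, define
$$(x\cdot c)(o_0,\dots,o_m)=\sum_{\substack{X\subset\{1,\dots,d+e\}\\|X|=d}}x_{X^c}\otimes c(o_0|_X,\dots,o_m|_X),$$
where $x_{X^c}$ is $x$ placed in the tensor positions outside $X$. This makes $\mathcal C$ a complex of $GL_n$-equivariant $D$-modules. The induced action on cohomology is the transfer product.

Put $\mathcal M^b=\bigoplus_dH^b(\Sigma_d,k)$. By theorems of Dold and Nakaoka, $\mathcal M^b$ is free of finite rank over the divided power algebra in one variable (see [NS, §1.5]). For $b=0$, it is that algebra itself. Shapiro's lemma and the Künneth formula give an isomorphism of $D$-modules, compatible with weights,
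$$H^b(\mathcal C)=\bigoplus_{b_1+\dots+b_n=b}\mathcal M^{b_1}\otimes\dots\otimes\mathcal M^{b_n}.\tag{6.2}$$

Thus $H^b(\mathcal C)$ is a finite free $D$-module. It has a basis of weight vectors whose weights each have at most $b$ nonzero coordinates. Filtering by the degrees of the generators gives the following.

$(\dagger)$ *As a $B$-module, $H^b(\mathcal C)$ has a finite filtration with quotients $D\otimes\eta$, where each $\eta$ has at most $b$ nonzero coordinates.*

Since $H^b(\Sigma_d,k)=0$ for $0<b\le2p-4$, equations (6.1) and (6.2) also recover the comparison of [KN]:
$$H^i(\Sigma_d,S^\lambda)=H^i(B,D\otimes\lambda)\cong\operatorname{Ext}^i_{GL_n}(\Delta(\lambda),\Delta(d\varepsilon_1))\qquad(i\le2p-4).\tag{6.3}$$

### 6.2. Proof of Theorem C(1)

For a power $q$ of $p$, let $D_{<q}\subset D$ be the finite-dimensional subalgebra generated by divided powers of order less than $q$. The ring $D$ is the union of these subalgebras and is free over each. Hence $D$ is coherent.

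By (6.2), the complex $\tau_{\le i}\mathcal C$ has finitely presented cohomology. It therefore has an equivariant resolution with terms $P^m=D\otimes V^m$, $m\le i$, where the $V^m$ are finite-dimensional $B$-modules. So it is quasi-isomorphic to
$$P=\big[\operatorname{coker}(P^{-1}\to P^0)\to P^1\to\dots\to P^i\big].$$
Choose $q=p^e$ so that the finitely many matrices involved here have entries in $D_{<q}$.

The ring $A=k[x_1,\dots,x_n]$ acts on its graded dual $D$ by contraction. The subring $A'=k[x_1^q,\dots,x_n^q]$ commutes with multiplication by $D_{<q}$. This is the congruence
$$\binom{t+q}{u}\equiv\binom tu\pmod p\qquad(0\le u<q),$$
which also underlies [MS1]. Thus $P$ is a complex of equivariant $A'$-modules. Its graded dual $P^\vee$ has finitely generated terms.

By graded local duality, $P$ is the local cohomology complex at the origin of
$$K=R\operatorname{Hom}_{A'}(P^\vee,\omega_{A'})[n].$$
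This is a bounded coherent complex on $[\operatorname{Spec}A'/B]$.

The Frobenius kernel $B_{(e)}$ acts trivially on $A'$, so there is a morphism
$$\pi:[\operatorname{Spec}A'/B]\to[\operatorname{Spec}A'/(B/B_{(e)})]\cong\mathcal X.$$
For $\chi_0\in\{0,\dots,q-1\}^n$, put $K_{\chi_0}=R\pi_*(K(\chi_0))\in\mathbf D^+$. The projection formula gives
$$H^i(B,\mathcal C\otimes(\chi_0+q\psi))=H^i_0(K_{\chi_0}(\psi)),$$
where the subscript $0$ denotes the orbit $\{0\}$.

Let $f(\chi)=\dim H^i(B,\mathcal C\otimes\chi)$. By Corollary 5.4, each of the finitely many functions $\psi\mapsto f(\chi_0+q\psi)$ is $p$-automatic and $p$-stable. It follows directly from the definitions that $f$ has both properties. By (6.1), this proves the first assertion.

An automatic function is bounded, so we have a bound for each $p$. For all $p$ with $2p-4\ge i$, Theorem A and (6.3) give a common bound. Only finitely many primes remain. ∎

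### 6.3. Removing the dependence on the number of parts

**Lemma 6.1.** If $\mu\vdash d$ has at least $4i+2$ nonzero parts and all parts are divisible by $p$, then $H^i(\Sigma_d,S^\mu)=0$.

*Proof.* Let $n$ be the number of parts. Let $L=GL_2^{\,2i+1}\times GL_1^{\,n-4i-2}$ be the block diagonal Levi subgroup, and write $B=B_L\ltimes U'$.

Each homogeneous piece of $D$ has a $B$-filtration with $U'$ acting trivially on the quotients. The associated graded module is that same piece as an $L$-module. Filtering $U'$ by root subgroups shows that each weight of $H^c(U',k)$ is a sum of multiples of at most $c$ roots. Such a weight has at most $2c$ nonzero coordinates.

Suppose $H^i(\Sigma_d,S^\mu)\ne0$. By (6.1), $(\dagger)$ and the Hochschild–Serre spectral sequence,
$$H^a(B_L,D\otimes(\mu+\eta+\zeta))\ne0$$
for some $a+b+c=i$, where $\eta$ and $\zeta$ have at most $b$ and $2c$ nonzero coordinates respectively.

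The Künneth formula expresses this cohomology as a tensor product over the blocks of $L$. On at least $2i+1-b-2c>a$ of the $GL_2$ blocks, both $\eta$ and $\zeta$ vanish. On such a block, the degree-zero cohomology is
$$\operatorname{Hom}_{B\cap GL_2}(k[x,y]_{u+v},(u,v)),$$
with $u,v$ positive multiples of $p$. This space is zero, because the nilpotent element $y\partial_x$ of the Lie algebra sends $x^{u+1}y^{v-1}$ to $x^uy^v$.

More than $a$ tensor factors therefore vanish in degree zero. The product then vanishes in degree $a$, a contradiction. ∎

### 6.4. Proof of Theorem C(2) and C(3)

By Lemma 6.1, if $\lambda$ has more than $4i+1$ parts, all the groups with $a\ge1$ vanish. For the other partitions take $n=4i+1$. Part 1, with $\chi=0$ and $s=0$, gives a threshold depending only on $i$ and $p$. This already answers Hemmer's question for each prime.

It remains to treat the primes with $i\le2p-4$ uniformly and to identify the stable value. Consider the trace map of the inclusion $W_1\subset W$:
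$$\gamma:\omega_{W_1}[1]=\mathcal O_1(\varepsilon_1)[1]\longrightarrow\omega_W[n]=\mathcal O(\varepsilon_1+\dots+\varepsilon_n)[n].$$
It induces an isomorphism on every $H^*_t$, for the following reasons.

- For $t=0$, the map on local cohomology is the inclusion $D(W_1)\subset D(W)$. Only the degree-zero parts contribute to $B$-cohomology, and these agree.
- For $t=1$, it identifies $\omega_{W_1}|_{\mathcal U_1}$, which has weight zero, with the first step of the filtration (3.2) twisted by $\omega_W$. The other steps have $h_1<0$, so they have no cohomology by (3.1).
- For $t\ge2$, the source vanishes on $\mathcal U_t$. The cocharacter $\varepsilon_j\mapsto j-t$ is negative on $\varepsilon_1+\dots+\varepsilon_t$, which is the weight of $\det N_t\otimes\omega_W$. So the target has no cohomology, by (3.1) and (3.2).

Apply Lemma 5.1(2) to the cone of $\gamma$. Together with (2.2) and (6.3), it gives
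$$H^i(\Sigma_{p^ad},S^{p^a\lambda})\cong H^i(B,D(W_1)\otimes p^a\lambda)=H^i\big(B,p^a(\lambda-d\varepsilon_1)\big)$$
for all $a$ beyond a threshold depending only on $i$.

Finally, the natural map $\mathcal O_0\to RF_*\mathcal O_0$ is an isomorphism on every $H^*_t$. Apply Lemma 5.1(2) to its cone. It follows that $H^i(B,p^a\nu)\cong H^i(B,p^{a+1}\nu)$ for all weights $\nu$, again beyond a threshold depending only on $i$.

Take $c(i)\ge1$ to be the maximum of these two thresholds and of the thresholds for the finitely many primes with $2p-4<i$. ∎

As a check, $H^1(B,\nu)$ is nonzero exactly when $-\nu$ is a power of $p$ times a simple root. So for odd $p$, the stable first cohomology is nonzero exactly for the partitions $\lambda=(\lambda_1,p^e)$. This agrees with the computations in [H1, DG].
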